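\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\pr}{pr}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
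\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\der}{\mathrm{d}}

\begin{document}
\baselineskip=15pt
\title[Irrationality of almost all quotient varieties]{Irrationality of almost all quotient varieties \\ via Pfister forms and differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jezernik and S\'anchez used the Bogomolov multiplier to show that the $p$-groups with stably irrational quotient varieties have logarithmic density one. We replace logarithmic density by natural density. For every prime $p$, the quotient of a faithful complex representation fails to be retract rational for all but a proportion $p^{-cn^2}$ of the groups of order $p^n$. Hence Noether's problem has a negative answer for almost all finite groups. The Bogomolov multiplier cannot detect this, since we also show that it almost always vanishes. For $p=2$ we construct instead an unramified Pfister form of large dimension. For odd $p$ we degenerate the quotient to characteristic $p$ and use a differential form. The passage from random commutator maps to all groups rests on the recent enumeration theorems of Su--Xia and Li--Qiao.
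\end{abstract}
\maketitle

\section{Introduction}

\subsection{Noether's problem}

Let $G$ be a finite group and $W$ a faithful complex representation of $G$. {\em Noether's problem} asks whether $W/G$ is rational. One may relax the question along the implications
\[
\text{rational} \Longrightarrow \text{stably rational} \Longrightarrow \text{retract rational}.
\]
The last two properties depend only on $G$. The weakest one is equivalent to the existence of a generic polynomial for $G$, and this remains true over any infinite ground field (see \cite{Sal84b} and \cite[Chapter 5]{JLY02}). The answer is positive for many familiar groups. The alternating groups were added to the list very recently \cite{STZ26}.

\subsection{Known counterexamples}

Saltman \cite{Sal84a} found the first counterexamples over $\CC$ by means of the unramified Brauer group. Bogomolov \cite{Bog87} identified this invariant with the group $\B_0(G)$ of classes in $\HH^2(G,\QQ/\ZZ)$ that vanish on all abelian subgroups, now called the {\em Bogomolov multiplier}. Peyre \cite{Pey08} obtained counterexamples with $\B_0(G)=0$ from unramified cohomology of degree three, and further ones were found by Hoshi, Kang and Yamasaki \cite{HKY20}.

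\subsection{Log-generic and generic groups}

Jezernik and S\'anchez \cite{JS18} studied how common the counterexamples are. Write $\#_{all}(n)$ for the number of isomorphism classes of groups of order $p^n$. Their main theorem states that, for fixed $p>2$ and $M$, the number $\#_{\B_0\geq M}(n)$ of those with $|\B_0(G)|\geq M$ satisfies
\begin{equation}\label{e:JS}
\lim_{n\to\infty}\frac{\log_p \#_{\B_0\geq M}(n)}{\log_p \#_{all}(n)}=1.
\end{equation}
In this sense a {\em log-generic} $p$-group has a stably irrational quotient variety. The denominator grows like $\frac{2}{27}n^3$, so \eqref{e:JS} leaves open whether counterexamples make up a positive proportion of all groups.

The shape of a typical group has since been determined. Su and Xia \cite{SX26}, and independently Li and Qiao \cite{LQ26}, proved that almost all $p$-groups have a central elementary abelian Frattini subgroup, and that almost all finite groups are $2$-groups.

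\subsection{Contributions and reader's guide}

We settle Noether's problem for a typical group (Theorem \ref{t:main}).

\begin{theorem*}[$n\to\infty$]
Let $p$ be any prime. Let $\#_{irr}(n)$ be the number of groups of order $p^n$ for which $W/G$ is not retract rational. There is a constant $c>0$, depending only on $p$, such that for all large $n$,
\[
\frac{\#_{irr}(n)}{\#_{all}(n)}\geq 1-p^{-cn^2}.
\]
\end{theorem*}

\begin{corollary*}
As $x\to\infty$, a proportion tending to $1$ of the groups of order at most $x$ are counterexamples to Noether's problem, and have no generic polynomial, over every field of characteristic zero.
\end{corollary*}

This cannot be proved by removing the logarithms from \eqref{e:JS}. We show that $\B_0(G)=0$ for all but a proportion $p^{-cn^2}$ of the groups of order $p^n$ (Theorem \ref{t:B0}). Other obstructions are needed, and most of the paper is spent constructing them.

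\smallskip

In Section \ref{s:overture} we fix notation and state the results of the preprint \cite{SX26} that we use. They serve only to pass from random commutator maps to isomorphism classes of groups.

\smallskip

In Section \ref{s:two} we treat $p=2$. An irreducible representation of dimension $2^m$ gives an $m$-fold Pfister form over $\CC(W)^G$. We show that it is anisotropic, and that it is unramified under a condition on centralizers (Theorem \ref{t:two}).

\smallskip

In Section \ref{s:odd} we treat odd $p$. We build a model of the quotient in mixed characteristic whose special fibre is a quotient by $\alpha_p^d$. That fibre carries a natural $d$-form, which obstructs retract rationality when two numerical invariants of the commutator map satisfy an inequality (Theorem \ref{t:odd}). The criterion already applies to a group of order $p^6$ with trivial Bogomolov multiplier when $p\geq5$ (Example \ref{ex:free}).

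\smallskip

In Section \ref{s:generic} we verify both criteria for random commutator maps. The estimates also apply to the second regime of \cite{JS18}. For a subspace $L\leq\bigwedge^2\FF_p^d$, let $G_L$ be the $d$-generator group of exponent $p$ and class at most two whose space of commutator relations is $L$. We prove the following (Theorem \ref{t:large_p}).

\begin{theorem*}[$p\to\infty$]
Fix $d\geq 8$ and $s$ with $\sqrt{2d+2}<s\leq\binom d2$. The proportion of subspaces $L$ of codimension $s$ for which $G_L$ has a retract rational quotient variety is $O(1/p)$.
\end{theorem*}

In \cite{JS18}, generic irrationality is obtained for $s\geq 2d-3$, and for smaller $s$ the multiplier is shown to vanish on a positive proportion of the subspaces.

\section{Overture}\label{s:overture}

\noindent We recall the notion of rationality that we obstruct and reduce the counting of groups to probability estimates for alternating maps.

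\subsection{Retract rationality}

A variety is {\em retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. This is a stable birational invariant \cite{Sal84b}. By the no-name lemma, the stable birational class of $W/G$ does not depend on the faithful representation $W$. If $F$ is the function field of a retract rational complex variety, then the unramified cohomology groups $\HH^m_{nr}(F/\CC,\ZZ/2)$ vanish for $m>0$ (see \cite[Proposition 2.15]{Mer08}).

\subsection{Commutator maps}

A $p$-group {\em of type $(d,s)$} is a group $G$ with a central subgroup $Z\cong\FF_p^s$ such that $V=G/Z\cong\FF_p^d$. We always assume $d,s\geq1$. Commutators define an alternating bilinear map $\beta\colon V\times V\to Z$. For $\chi$ in the dual space $Z^*$ and $v\in V$, put
\[
b_\chi=\chi\circ\beta,\qquad C(v)=\{v'\in V\mid \beta(v,v')=0\}.
\]
Thus $C(v)$ is the image in $V$ of the centralizer of any lift of $v$. We write $e_1,\dots,e_d$ for a basis of $V$.

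Let $k=\overline{\FF}_p$. We attach two integers to $\beta$:
\begin{align*}
\iota(\beta)&=\max\{\dim U\mid U\leq V\otimes k,\ \beta(U,U)=0\},\\
\mu(\beta)&=\min\{\operatorname{rank}\beta(v,\cdot)\mid 0\neq v\in V\otimes k\}.
\end{align*}
By the Nullstellensatz, they do not change if $k$ is replaced by a larger algebraically closed field. So over any field of characteristic $p$, isotropic subspaces have dimension at most $\iota(\beta)$, and $\beta(v,\cdot)$ has rank at least $\mu(\beta)$ for $v\neq0$.

\subsection{Counting groups}

Let $\mathcal P_{d,s}$ be the set of pairs $(\beta,\pi)$, where $\beta\colon V\times V\to Z$ is alternating and $\pi\colon V\to Z$ is linear if $p$ is odd, and quadratic with polarization $\beta$ if $p=2$. Every $\beta$ occurs in exactly $p^{ds}$ pairs. Call a pair {\em spanning} if its values span $Z$. The group $\Gamma=\GL(V)\times\GL(Z)$ acts on $\mathcal P_{d,s}$.

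\begin{theorem}[Su--Xia]\label{t:SX}
Fix a prime $p$. There is $c>0$ such that the following hold.
\begin{enumerate}
\item For large $n$, all but a proportion $p^{-cn^2}$ of the groups of order $p^n$ have a central elementary abelian Frattini subgroup.
\item Taking commutators and $p$-th powers gives a bijection from the isomorphism classes of groups of type $(d,s)$ with $Z=\Phi(G)$ to the $\Gamma$-orbits of spanning pairs.
\item For large $d$ and $d/3\leq s\leq 2d/3$, at least half of the pairs in $\mathcal P_{d,s}$ are spanning, and the average order of the stabilizer of a pair is at most $1+p^{-cd^2}$.
\item The proportion of groups of order $2^{\lfloor\log_2x\rfloor}$ among all groups of order at most $x$ tends to $1$.
\end{enumerate}
\end{theorem}

In \cite{SX26}, these are respectively Theorem 1.3, Proposition 2.4, Lemma 2.5 with Corollary 3.4, and Theorem 1.1. Parts (1) and (4) are also proved in \cite{LQ26}.

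Fix $p$. We call a $\Gamma$-invariant property of alternating maps {\em typical} if there is $c>0$ such that, for all large $d$ and all $d/3\leq s\leq 2d/3$, a uniformly random $\beta$ fails to have it with probability at most $p^{-cd^2}$.

\begin{lemma}\label{l:transfer}
Given a typical property, there is $c>0$ such that, for large $n$, all but a proportion $p^{-cn^2}$ of the groups of order $p^n$ are of some type $(d,s)$ with a commutator map that has the property.
\end{lemma}
\begin{proof}
By Theorem \ref{t:SX}(1), we may restrict to groups of type $(d,s)$ with $Z=\Phi(G)$ and $d+s=n$. There are at most $p^{s\binom{d+1}{2}}$ of each type. If $s\notin[d/3,2d/3]$, then $d/n\notin[3/5,3/4]$, and this number is at most $p^{\frac{9}{125}n^3+O(n^2)}$. That is negligible against Higman's lower bound $p^{\frac2{27}n^3-O(n^2)}$ for $\#_{all}(n)$ \cite{Hig60}.

For the remaining types, let $\mathcal E$ be the set of spanning pairs whose $\beta$ fails the property. The number of orbits in $\mathcal E$ is
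\[
\frac1{|\Gamma|}\sum_{x\in\mathcal E}|\mathrm{Stab}(x)|\leq\frac{|\mathcal E|+p^{-cd^2}|\mathcal P_{d,s}|}{|\Gamma|},
\]
while there are at least $|\mathcal P_{d,s}|/(2|\Gamma|)$ orbits of spanning pairs.
\end{proof}

\section{Via Pfister forms}\label{s:two}

\noindent In this section $p=2$. We construct a cohomological invariant of $G$-torsors and show that its generic value is unramified and non-zero. Invariants of decomposable involutions obtained from Pfister forms go back to \cite{BPQ03}. For Pfister forms in equivariant birational geometry, see also \cite{HT26}.

\subsection{The criterion}

Consider the following condition on $\beta$.
\begin{itemize}
\item[(H)] For all $0\neq\chi\in Z^*$ and $0\neq v\in V$, there are $x,y\in V$ with
\[
b_\chi(x,C(v))=b_\chi(y,C(v))=0,\qquad b_\chi(x,y)=1.
\]
\end{itemize}

\begin{theorem}\label{t:two}
Let $G$ be a $2$-group of type $(d,s)$ satisfying {\rm(H)}, and let $2m$ be the least rank of a form $b_\chi$ with $\chi\neq0$. Then $m\geq1$ and
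\[
\HH^m_{nr}(\CC(W)^G/\CC,\ZZ/2)\neq0.
\]
In particular, $W/G$ is not retract rational.
\end{theorem}

The proof uses three known theorems. The first two hold over any field of characteristic different from $2$.
\begin{itemize}
\item If a split algebra with orthogonal involution is a tensor product of $m$ quaternion algebras with involution, then the involution is adjoint to an $m$-fold Pfister form (Becher \cite{Bec08}).
\item The symbol $(a_1)\cup\dots\cup(a_m)$ depends only on the isometry class of the Pfister form $\langle\!\langle a_1,\dots,a_m\rangle\!\rangle$, and it vanishes exactly when the form is isotropic (a consequence of the Milnor conjecture, see \cite{OVV07}).
\item Let $W$ be a faithful complex representation of least dimension of a finite $p$-group $G$. If $W\dashrightarrow Y$ is a dominant equivariant rational map to a variety with a faithful $G$-action, then $\dim Y=\dim W$ (Karpenko--Merkurjev \cite[Theorem 4.1]{KM08}).
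\end{itemize}

\subsection{The invariant}

Condition (H) forces $b_\chi\neq0$ for $\chi\neq0$, and $C(v)\neq V$ for $v\neq0$. Hence $m\geq1$ and $Z$ is the whole centre of $G$. A non-trivial normal subgroup meets the centre, so a representation is faithful if and only if the central characters of its constituents span $Z^*$. An irreducible representation with central character $(-1)^\chi$ has dimension $2^{\operatorname{rank}(b_\chi)/2}$.

Unramified cohomology is a stable birational invariant, so we may take $W$ faithful of least dimension. Then
\[
W=W_1\oplus\dots\oplus W_s,
\]
where the $W_i$ are irreducible and their central characters $\chi_i$ form a basis of $Z^*$. Any $\chi\neq0$ can be exchanged for some $\chi_i$ in this basis. By minimality we may therefore assume that $b=b_{\chi_1}$ has rank $2m$.

The group $V$ acts on $A=\End(W_1)$ by conjugation. For $x\in V$, let $P_x\in A$ be the image of a lift of $x$, rescaled so that $P_x^2=1$. Then $v\in V$ multiplies $P_x$ by $(-1)^{b(v,x)}$. Choose $x_1,y_1,\dots,x_m,y_m\in V$ forming a symplectic basis modulo the radical of $b$. The elements $P_{x_i},P_{y_i}$ generate a $V$-stable subalgebra $A_i\cong M_2(\CC)$, and $A=A_1\otimes\dots\otimes A_m$.

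Let $\sigma_i$ be the orthogonal involution of $A_i$ fixing $P_{x_i}$ and $P_{y_i}$, and put $\sigma=\bigotimes_i\sigma_i$. Each $\sigma_i$ commutes with $V$. Each $P_x$ is a scalar multiple of a monomial in the generators, so $\sigma(P_x)=\pm P_x$. Let $Q$ be a non-degenerate quadratic form on $W_1$ with adjoint involution $\sigma$.

Let $F\supseteq\CC$ be a field and $\rho\colon\Gal(\overline F/F)\to G$ a continuous homomorphism. Twisting $(A,\sigma)$ by $\rho$ gives an $F$-algebra with involution $(A_\rho,\sigma_\rho)$, which depends only on the composite of $\rho$ with $G\to V$. It is the tensor product of the twists of the $(A_i,\sigma_i)$. It is also split, being the endomorphism algebra of the twist of $W_1$. By Becher's theorem, $\sigma_\rho$ is adjoint to an $m$-fold Pfister form. This form is unique, since similar Pfister forms are isometric. Denote its symbol by
\[
e(\rho)\in\HH^m(F,\ZZ/2).
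\]
The construction commutes with field extensions. From now on $F=\CC(W)^G$, and $\rho$ corresponds to the extension $\CC(W)/F$.

\subsection{Residues}

\begin{lemma}\label{l:unramified}
The class $e(\rho)$ is unramified.
\end{lemma}
\begin{proof}
Complete $F$ at a discrete valuation trivial on $\CC$. The result is $\kappa(\!(t)\!)$ with $\kappa\supseteq\CC$, and its absolute Galois group is $\Gal(\overline\kappa/\kappa)\times\widehat\ZZ$. Let $v\in V$ be the image of a generator of the inertia factor $\widehat\ZZ$.

If $v=0$, then over the completion $\rho$ agrees modulo $Z$ with the inflation of its restriction to $\Gal(\overline\kappa/\kappa)$. So $e(\rho)$ comes from $\kappa$ and has zero residue.

If $v\neq0$, then the local Galois group maps into $C(v)$, because inertia is central. Apply (H) to $\chi_1$ and $v$. The resulting elements $P_x,P_y$ are fixed by $C(v)$, so they belong to the twisted algebra over $\kappa(\!(t)\!)$. They anticommute. Hence one of $P_x$, $P_y$, $\sqrt{-1}\,P_xP_y$ is an element $P$ with $P^2=1$ and $\sigma(P)=-P$. The idempotent $\varepsilon=(1+P)/2$ is non-zero and satisfies $\sigma(\varepsilon)\varepsilon=0$, so its image is a non-zero totally isotropic subspace. Thus $e(\rho)$ vanishes over the completion, and so does its residue.
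\end{proof}

\subsection{Anisotropy}

\begin{lemma}\label{l:anisotropic}
The class $e(\rho)$ is non-zero.
\end{lemma}
\begin{proof}
The twist of $W_1$ is $(W_1\otimes\CC(W))^G$, the $F$-space of equivariant rational maps $W\dashrightarrow W_1$. A quadratic form on it with adjoint involution $\sigma_\rho$ becomes proportional to $Q$ over $\CC(W)$. If $e(\rho)=0$, there is therefore a non-zero equivariant map $f\colon W\dashrightarrow W_1$ with $Q\circ f=0$. Let $Y$ be the closure of the image of
\[
(f,\pr_2,\dots,\pr_s)\colon W\dashrightarrow W.
\]
It lies in the hypersurface $Q\circ\pr_1=0$, so $\dim Y<\dim W$. All $s$ components of a general point of $Y$ are non-zero. Hence $Z$ acts faithfully on $Y$, and so does $G$. This contradicts the theorem of Karpenko and Merkurjev.
\end{proof}

Lemmas \ref{l:unramified} and \ref{l:anisotropic} prove Theorem \ref{t:two}.

\section{Via differential forms}\label{s:odd}

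\noindent In this section $p$ is odd. The use of differential forms in characteristic $p$ against rationality in characteristic zero is due to Koll\'ar \cite{Kol95}. Totaro \cite{Tot16} combined it with the specialization method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CP16}. As in the work of Schreieder \cite{Sch19}, we avoid resolving singularities by showing that the obstruction vanishes over them. What degenerates in our case is the acting group.

\subsection{The criterion}

\begin{theorem}\label{t:odd}
Let $p$ be odd and let $G$ be a $p$-group of type $(d,s)$ with
\begin{equation}\label{e:criterion}
(p-2)\,\mu(\beta)>p\,\iota(\beta).
\end{equation}
Then $W/G$ is not retract rational.
\end{theorem}

We assume \eqref{e:criterion} throughout the proof and fix a basis $\mathcal B$ of $Z^*$. All modules of differentials are taken over $\FF_p$. For $k$-algebras this is the same as taking them over $k$.

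\subsection{Weyl algebras}\label{ss:weyl}

Let $E$ be a field of characteristic $p$. The map sending $x\dlog y$ to the cyclic algebra $[x,y)$ induces an isomorphism
\[
\operatorname{coker}\bigl(\gamma-1\colon\Omega^1_E\to\Omega^1_E/\der E\bigr)\cong\Br(E)[p],
\]
where $\gamma(x\dlog y)=x^p\dlog y$ is the inverse Cartier operator (see \cite[Section 9.2]{GS17}). Consider the central simple algebra of degree $p$ with generators $\xi,\eta$ and relations
\begin{equation}\label{e:weyl}
\xi^p=u_i,\qquad\eta^p=u_j,\qquad \xi\eta-\eta\xi=1,
\end{equation}
where $u_i,u_j\in E$. The element $\tau=\eta\xi$ satisfies $\tau^p-\tau=u_iu_j$ and $\eta\tau=(\tau-1)\eta$. So this algebra corresponds to $u_i\,\der u_j$, up to a sign fixed by conventions.

For $u=(u_1,\dots,u_d)\in E^d$, put
\[
\theta_\chi(u)=\sum_{i<j}b_\chi(e_i,e_j)\,u_i\,\der u_j,\qquad
\omega(u)=\der u_1\wedge\dots\wedge\der u_d.
\]
We call $u$ {\em split} if $\theta_\chi(u)$ has trivial Brauer class for every $\chi\in\mathcal B$.

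\subsection{Bounding the poles}

The next proposition is the main step. If a split tuple has a pole that cannot be removed by $p$-th powers, then its derivatives must be small in many other directions, and these outweigh the pole. The estimate on $h_l$ in the proof is of the kind found in Kato's theory of Swan conductors \cite{Kat89}.

\begin{proposition}\label{p:poles}
Let $E$ be a complete discretely valued field of characteristic $p$ with $[E:E^p]<\infty$ and valuation ring $\mathcal O_E$. Let $u\in E^d$ be split. Then at least one of the following holds.
\begin{enumerate}
\item Every $u_i$ lies in $\mathcal O_E+E^p$.
\item We have $\omega(u)=c\,\dlog w_1\wedge\dots\wedge\dlog w_d$ with $w_i\in E^\times$ and $|c|<1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $\omega(u)\neq0$, so that the $u_i$ are $p$-independent.

\smallskip
{\em An adapted $p$-basis.}
Every field $E'$ between $E^p$ and $E$ is closed in $E$. The distance from an element outside $E'$ to $E'$ is therefore positive, and it is attained because the valuation is discrete. Put $E_0=E^p$. For $j=1,\dots,d$, choose an index $i_j$ for which the distance $r_j$ from $u_{i_j}$ to $E_{j-1}$ is largest. Choose $w_j\in u_{i_j}+E_{j-1}$ with $|w_j|=r_j$, and put $E_j=E_{j-1}(w_j)$. Then
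\[
r_1\geq\dots\geq r_d>0,\qquad\omega(u)=\pm\,\der w_1\wedge\dots\wedge\der w_d.
\]
If $r_1\leq1$, then (1) holds. We assume $r_1>1$ and prove that $r_1\cdots r_d<1$, which gives (2).

Continue the sequence to a $p$-basis $w_1,\dots,w_N$ of $E$, always taking $w_j$ of least absolute value in $w_j+E_{j-1}$. The powers $1,w_j,\dots,w_j^{p-1}$ are orthogonal over $E_{j-1}$, in the sense that the absolute value of a linear combination is the largest absolute value of a term. Indeed, either $|w_j|$ has order $p$ modulo $|E_{j-1}^\times|$, or we can rescale $w_j$ to a unit, whose residue then has degree $p$ over the residue field of $E_{j-1}$. By induction, the monomials $\prod_jw_j^{n_j}$ with $0\leq n_j<p$ form an orthogonal basis of $E$ over $E^p$.

The derivations $D_l=w_l\,\partial/\partial w_l$ are diagonal in this basis, with eigenvalues in $\FF_p$. So they commute, $D_l^p=D_l$, and $|D_lf|\leq|f|$ for all $f\in E$. Moreover, $D_l$ kills $E_{l-1}$. For $l\leq d$ this gives $|D_lu_i|\leq r_l$ for all $i$, and so
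\[
v_l=w_l^{-1}(D_lu_1,\dots,D_lu_d)\in\mathcal O_E^d.
\]
The $i_l$-th coordinate of $v_l$ is $1$, and its $i_j$-th coordinate is $0$ for $j<l$. The reductions $\bar v_1,\dots,\bar v_d$ therefore form a basis of $V\otimes\kappa$, where $\kappa$ is the residue field of $E$.

\smallskip
{\em The inequality.}
We claim that for $j<l\leq d$,
\begin{equation}\label{e:key}
r_j>1\ \text{ and }\ \beta(\bar v_j,\bar v_l)\neq0
\quad\Longrightarrow\quad r_l\leq r_j^{-(1-2/p)}.
\end{equation}
Choose $\chi\in\mathcal B$ with $b_\chi(\bar v_j,\bar v_l)\neq0$. Write $\theta=\theta_\chi(u)$ and $a_{ii'}=b_\chi(e_i,e_{i'})$. Since $u$ is split, there are $g,h_1,\dots,h_N\in E$ with $\theta=\der g+\sum_n(h_n^p-h_n)\dlog w_n$. Equivalently,
\begin{equation}\label{e:split}
\theta(D_n)=D_ng+h_n^p-h_n\qquad(1\leq n\leq N).
\end{equation}
Write $u_i=c_i+y_i$ with $c_i\in E_{j-1}$ and $|y_i|\leq r_j$. For $n\geq j$ we have $D_nc_i=0$, so
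\[
\theta(D_n)=D_n\Bigl(\sum_{i<i'}a_{ii'}c_iy_{i'}\Bigr)+\sum_{i<i'}a_{ii'}y_iD_ny_{i'}.
\]
The operator $\Pi=1-D_n^{p-1}$ kills the image of $D_n$, fixes $p$-th powers and does not increase absolute values. Applying it to \eqref{e:split} gives $|h_n^p-\Pi h_n|\leq r_j^2$. If $|h_n|>1$, the left side equals $|h_n|^p$. As $r_j>1$, we obtain in either case
\[
|h_n|\leq r_j^{2/p}\qquad(n\geq j).
\]
Now compute $D_j\theta(D_l)-D_l\theta(D_j)$, first from the definition of $\theta$ and then from \eqref{e:split}. The result is
\[
w_jw_l\,b_\chi(v_j,v_l)=D_lh_j-D_jh_l.
\]
Since $b_\chi(v_j,v_l)$ is a unit, $r_jr_l\leq r_j^{2/p}$. This proves \eqref{e:key}.

\smallskip
{\em Counting directions.}
By \eqref{e:key}, the vectors $\bar v_j$ with $r_j>1$ span an isotropic subspace. So there are at most $\iota(\beta)$ such indices $j$. On the other hand, $\beta(\bar v_1,\bar v_l)\neq0$ for at least $\mu(\beta)$ indices $l$, and each of them has $r_l\leq r_1^{-(1-2/p)}$. All other $r_l$ are at most $1$. By \eqref{e:criterion},
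\[
r_1\cdots r_d\leq r_1^{\,\iota(\beta)-(1-2/p)\mu(\beta)}<1.\qedhere
\]
\end{proof}

\subsection{The integral model}\label{ss:model}

Let $K$ be a finite extension of the fraction field of the Witt vectors of $k$, containing a primitive $p$-th root of unity $\zeta$ and an element $\lambda$ with
\[
\lambda^2=\zeta-1.
\]
Let $O$ be its ring of integers, and fix an isomorphism $\overline K\cong\CC$. All constructions below commute with enlarging $K$.

\subsubsection*{The group scheme}

Put $\phi(z)=\lambda^{-p}((1+\lambda z)^p-1)$. Since $p$ is a unit multiple of $\lambda^{2p-2}$, this is a monic polynomial over $O$ with reduction $z^p$. The law $z*z'=z+z'+\lambda zz'$ makes
\[
\mathcal G=\Spec O[z,(1+\lambda z)^{-1}]
\]
a group scheme with finite flat subgroup $\cC=\Spec O[z]/(\phi)$. The quotient map is $\phi\colon\mathcal G\to\Spec O[u,(1+\lambda^pu)^{-1}]$. These group schemes are standard (see \cite{SOS89}). The coordinate $1+\lambda z$ identifies $\cC_K$ with the $p$-th roots of unity, whereas $\cC_k=\alpha_p$. Put $\cV=\cC^d$, and use $\zeta$ to identify $\cV_K$ with $V$.

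\subsubsection*{The algebra}

Let $\cD$ be the $O$-algebra with generators $S,T$ and relations
\[
\phi(S)=\phi(T)=0,\qquad ST-TS=(1+\lambda T)(1+\lambda S).
\]
Related mixed characteristic forms of the Weyl algebra appear in \cite{Sal22}. The last relation reads $ST=\zeta TS+\lambda(S+T)+1$, so the $p^2$ monomials $T^jS^i$ with $0\leq i,j<p$ span $\cD$. Over $K$, the relations say that $S'=1+\lambda S$ and $T'=1+\lambda T$ satisfy
\begin{equation}\label{e:heisenberg}
S'^p=T'^p=1,\qquad S'T'=\zeta T'S'.
\end{equation}
Hence $\cD_K\cong M_p(K)$, and the monomials form an $O$-basis. The algebra $\cD_k$ acts irreducibly on $k[x]/(x^p)$, with $S$ acting as $\partial/\partial x$ and $T$ as $x$. So $\cD_k\cong M_p(k)$, and $\cD$ is an Azumaya algebra. The substitution $(S,T)\mapsto(z*S,z'*T)$ preserves the relations and defines an action of $\cC^2$ on $\cD$.

For $i<j$, let $\cD_{ij}$ be a copy of $\cD$ on which $\cV$ acts through its $i$-th and $j$-th factors. For $\chi\in\mathcal B$, lift $b_\chi(e_i,e_j)$ to $a_{ij}\in\{0,\dots,p-1\}$ and put
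\[
\cD_\chi=\bigotimes_{i<j}\cD_{ij}^{\otimes a_{ij}}.
\]
Let $P_\chi$ be the Severi--Brauer scheme of $\cD_\chi$, with the induced action of $\cV$.

\subsubsection*{The quotient}

The action $y\mapsto z*y$ of $\cC$ on $\mathcal G$ extends to $\PP^1_O$. Define
\[
Y=(\PP^1_O)^d\times\prod_{\chi\in\mathcal B}P_\chi,\qquad X=Y/\cV.
\]
The quotient is a projective $O$-scheme. Let $Y^\circ\subseteq Y$ be the open set where the scheme-theoretic stabilizer is trivial. It is the preimage of an open set $X^\circ\subseteq X$, and $Y^\circ\to X^\circ$ is a $\cV$-torsor (see \cite[Expos\'e V, Section 4]{SGA3}).

\begin{lemma}\label{l:generic_fibre}
The variety $X_\CC$ is stably birational to $W/G$.
\end{lemma}
\begin{proof}
Write $(P_\chi)_\CC=\PP(W_\chi)$. By \eqref{e:heisenberg}, the elements $e_i,e_j\in V$ act on $(\cD_{ij})_\CC$ as conjugation by $T'^{-1}$ and $S'$. So $V$ acts on $W_\chi$ projectively, with commutator pairing $\zeta^{\pm b_\chi}$. A central extension of $V$ by $\CC^\times$ is determined by its commutator pairing. The projective action therefore lifts to a representation of $G$ with central character $\zeta^{\pm\chi}$.

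In the coordinates $1+\lambda y_i$, the factor $(\PP^1)^d$ is birational to a faithful diagonal representation $\CC^d$ of $V$. Thus $W=\CC^d\oplus\bigoplus_\chi W_\chi$ is a faithful representation of $G$. The map $W/G\dashrightarrow X_\CC$ is generically a torsor under the split torus $\mathbb G_m^s/Z$, and we conclude by Hilbert's Theorem 90.
\end{proof}

\subsection{The special fibre}

Let $E\supseteq k$ be a field. Every $\alpha_p^d$-torsor over $E$ has the form
\[
T_u=\Spec E[y_1,\dots,y_d]/(y_i^p-u_i),
\]
with $u\in E^d$ unique modulo $p$-th powers. The same holds over any affine $k$-scheme. The forms $\omega(u)$ attached locally to $Y_k^\circ\to X_k^\circ$ therefore glue to a regular $d$-form $\omega$ on $X^\circ_k$. For $x\in X_k(E)$, define $\omega_x\in\Omega^d_E$ by
\[
\omega_x=\begin{cases}x^*\omega&\text{if }x\in X^\circ_k(E),\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{l:twist}
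Let $f\colon T_u\to Y_k$ be an equivariant morphism. Then $u$ is split. If the image of $f$ is not contained in $Y^\circ$, then $\omega(u)=0$.
\end{lemma}
\begin{proof}
The morphism $f$ defines an $E$-point $x$ of the twist $Y_u=(T_u\times_k Y_k)/\cV_k$. The twist of $P_\chi$ is the Severi--Brauer variety of the twist $A_\chi$ of $\cD_\chi$. The twist of a factor $\cD_{ij}$ is generated by the invariant elements $\xi=S+y_i$ and $\eta=T+y_j$, which satisfy \eqref{e:weyl}. So $A_\chi$ has Brauer class $\pm\theta_\chi(u)$. The point $x$ shows that $A_\chi=\End_E(M_\chi)$ for some vector space $M_\chi$, and it determines a line in $M_\chi$. In particular, $u$ is split.

Since $\cV_k$ is commutative, it acts on $Y_u$, and $Y_u$ becomes equivariantly isomorphic to $Y_k$ over $\overline E$. Suppose that $f$ does not map into $Y^\circ$. Then the stabilizer of $x$ is a non-trivial subgroup scheme of $\alpha_{p,E}^d$, so its Lie algebra contains a vector $0\neq v=(v_1,\dots,v_d)\in E^d$. As $\mu(\beta)>0$, there is $\chi\in\mathcal B$ with $b_\chi(\cdot,v)\neq0$.

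On a tensor factor of $A_\chi$ indexed by $(i,j)$, the vector $v$ acts as the derivation $\xi\mapsto v_i$, $\eta\mapsto v_j$. This is the commutator with $v_j\xi-v_i\eta$. Let $N\in A_\chi$ be the sum of these elements over all the factors. Since $p$ is odd, $p$-th powers are additive on elements whose commutators are central. Therefore
\[
N^p=\sum_{i<j}a_{ij}(v_j^pu_i-v_i^pu_j)=\sum_ib_\chi(e_i,v)^p\,u_i.
\]
As $v$ stabilizes $x$, the line in $M_\chi$ is an eigenline of $N$, with eigenvalue $c\in E$ say. The scalar $N^p$ then equals $c^p$. Differentiating gives the non-trivial linear relation $\sum_ib_\chi(e_i,v)^p\,\der u_i=0$, whence $\omega(u)=0$.
\end{proof}

\begin{proposition}\label{p:constant}
Let $F$ be a finitely generated field over $k$ and $f\colon\PP^1_F\to X_k$ a $k$-morphism. Then $\omega_{f(x)}\in\Omega^d_F$ is independent of $x\in\PP^1(F)$.
\end{proposition}
\begin{proof}
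This is clear if the image of $f$ misses $X^\circ$. Otherwise we pull back the torsor $Y^\circ\to X^\circ$ to the generic point. This gives $u\in F(t)^d$ and an equivariant morphism $T_u\to Y_k$ lying over $f$. By Lemma \ref{l:twist}, $u$ is split.

Let $x\in\PP^1_F$ be a closed point, with local ring $R$ and uniformizer $\varpi$. Since $R$ is finite over $R^p$, we have $\Omega^1_{\widehat R}=\Omega^1_R\otimes_R\widehat R$, a free module of finite rank. Apply Proposition \ref{p:poles} to the fraction field of $\widehat R$. In case (1), by density we can change $u$ by $p$-th powers from $F(t)$ so that $u\in R^d$. Then $\omega(u)$ is regular at $x$. In case (2),
\[
\omega(u)\in\varpi\,\Omega^d_{\widehat R}+\der\varpi\wedge\Omega^{d-1}_{\widehat R},
\]
so $\omega(u)$ is regular at $x$ and its pullback to $x$ is zero.

Thus $\omega(u)$ is a global section of
\[
\Omega^d_{\PP^1_F}=(\Omega^d_F\otimes_F\mathcal O)\oplus(\Omega^{d-1}_F\otimes_F\mathcal O(-2)).
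\]
It therefore comes from a form $\omega_0\in\Omega^d_F$, and its pullback to every $F$-point $x$ is $\omega_0$. If $f(x)\in X^\circ$, this says that $\omega_{f(x)}=\omega_0$. It remains to show that $\omega_0=0$ if $f(x)\notin X^\circ$ for some $F$-point $x$.

In case (2) we have just seen this. In case (1), take $u\in R^d$, so that $\omega_0=\omega(\bar u)$ for the reduction $\bar u\in F^d$. Suppose $\omega(\bar u)\neq0$. Then $F[y]/(y_i^p-\bar u_i)$ is a field, so $R'=R[y]/(y_i^p-u_i)$ is a discrete valuation ring. By properness, $T_u\to Y_k$ extends to $\Spec R'$. The extension is equivariant and lies over $f$, because this holds on the generic fibre, the sources are flat over $R$, and the targets are separated. Its closed fibre is an equivariant morphism $T_{\bar u}\to Y_k$ with image outside $Y^\circ$. This contradicts Lemma \ref{l:twist}.
\end{proof}

\subsection{Specialization}

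The last step is the specialization of $R$-equivalence (see \cite{Kol04,CP16}). We include the short argument.

\begin{proof}[Proof of Theorem \ref{t:odd}]
The open subscheme $\mathcal U=(\mathcal G^d\times\prod_\chi P_\chi)/\cV$ of $X^\circ$ is a product of Severi--Brauer schemes over $(\mathcal G/\cC)^d$. Hence $\mathcal U$ is smooth over $O$, and $\mathcal U_k$ is integral and smooth over $\Spec k[u_1,\dots,u_d]$. Let $R$ be the local ring of $X$ at the generic point of $\mathcal U_k$. It is a discrete valuation ring with fraction field $K(X)$ and residue field $F=k(\mathcal U_k)$. Let $x_1\in X(R)$ be the tautological point. Since $F$ is separable over $k(u_1,\dots,u_d)$, its reduction $\bar x_1\in X_k(F)$ satisfies
\[
\omega_{\bar x_1}=\der u_1\wedge\dots\wedge\der u_d\neq0.
\]

Suppose that $W/G$ is retract rational. By Lemma \ref{l:generic_fibre}, so is $X_\CC$. After enlarging $K$, there is a dense open $U\subseteq X_K$ with a $K$-point $x_0$, such that the identity of $U$ factors over $K$ through an open subset of an affine space. By properness $x_0$ extends to an $O$-point, which we view as an $R$-point. Its reduction is defined over $k$, so $\omega_{\bar x_0}=0$.

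Join the images of $x_0$ and $x_1$ by a line in the affine space. This gives a morphism $\PP^1_{K(X)}\to X$ sending $0$ to $x_0$ and $1$ to $x_1$. It extends to a morphism $\Sigma\to X$, where $\Sigma$ is obtained from $\PP^1_R$ by successively blowing up closed points of the special fibre \cite[Theorem 9.2.7]{Liu02}.

Any two $F$-points of $\Sigma_F$ are joined by a chain of $F$-morphisms $\PP^1_F\to\Sigma_F$, linked at images of $F$-points. This follows by induction on the number of blow-ups. Indeed, non-constant morphisms from $\PP^1_F$ lift to a blow-up, the fibre over a blown-up $F$-point is $\PP^1_F$, and the fibre over any other blown-up point has no $F$-points.

Apply this to the reductions of the sections $0$ and $1$ of $\Sigma$. Proposition \ref{p:constant} gives $\omega_{\bar x_0}=\omega_{\bar x_1}$, a contradiction.
\end{proof}

\begin{example}\label{ex:free}
Let $G$ be the free group of class two and exponent $p$ on $d$ generators. Here $\beta(v,v')=v\wedge v'$, so $\iota(\beta)=1$ and $\mu(\beta)=d-1$. Hence $W/G$ is not retract rational if $p\geq5$ and $d\geq3$, or if $p=3$ and $d\geq5$. All these groups have $\B_0(G)=0$ by \eqref{e:bogomolov} below. For $d=3$ the order is $p^6$.
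\end{example}

\section{Generic commutator maps}\label{s:generic}

\noindent We now let $\beta$ be uniformly random. Equivalently, for a basis $\chi_1,\dots,\chi_s$ of $Z^*$, the forms $b_{\chi_l}$ are independent and uniform. We check the criteria of the last two sections, deduce the theorems of the introduction, and finish with the Bogomolov multiplier.

\subsection{Radicals}

There are at most $4p^{a(d-a)}$ subspaces of dimension $a$ in $V$. Each lies in the radical of a uniformly random alternating form $b$ with probability $p^{-a(d-a)-\binom a2}$. Therefore
\begin{equation}\label{e:radical}
\Pr[\dim\operatorname{rad}b\geq a]\leq4p^{-\binom a2}.
\end{equation}
Put $\delta=\lfloor d/20\rfloor$. Summing \eqref{e:radical} over $\chi$ gives the following.

\begin{lemma}\label{l:radicals}
It is typical that $\dim\operatorname{rad}b_\chi\leq\delta$ for all $\chi\neq0$.
\end{lemma}

\subsection{The prime two}

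\begin{proposition}\label{p:typical_two}
For $p=2$, condition {\rm(H)} is typical.
\end{proposition}
\begin{proof}
Fix $\chi\neq0$ and $v\neq0$, and condition on $b=b_\chi$. By Lemma \ref{l:radicals} we need only consider $\dim\operatorname{rad}b\leq\delta$. Let $Z'$ be a complement of $\langle\chi\rangle$ in $Z^*$, and let $\Ann(v)\leq V^*$ be the annihilator of $v$. The linear map
\[
\ell\colon Z'\to\Ann(v),\qquad\psi\mapsto b_\psi(v,\cdot)
\]
is uniformly random and independent of $b$. All its values vanish on $C(v)$.

The subspace $I=\{b(x,\cdot)\mid b(x,v)=0\}$ has codimension at most $\delta$ in $\Ann(v)$. It carries the alternating form $\langle b(x,\cdot),b(y,\cdot)\rangle=b(x,y)$. The quotient $\bar I$ by the radical of this form has dimension at least $d-\delta-2\geq3\delta$.

Condition further on $\ell$ modulo $I$. The kernel of this map has dimension at least $s-1-\delta\geq4\delta$ for large $d$, and the restriction of $\ell$ to the kernel is a uniformly random linear map into $I$. We thus obtain $4\delta$ independent uniform elements of $I$ that vanish on $C(v)$. If (H) fails for $(\chi,v)$, they are pairwise orthogonal.

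If the first $2\delta$ of them span a subspace of $\bar I$ of dimension less than $\delta$, then at least $\delta$ of them lie in the span of their predecessors in $\bar I$. This has probability at most $2^{2\delta}(2^{-2\delta})^\delta$. Otherwise, the last $2\delta$ are orthogonal to the first $2\delta$ with probability at most $2^{-2\delta^2}$. Summing over all $(\chi,v)$ gives at most $2^{d+s+2\delta+1-2\delta^2}$, as required.
\end{proof}

\subsection{Odd primes}

The invariants $\iota$ and $\mu$ involve points over $k$, so a union bound over $\FF_p$-points is not available. We expose the equations one at a time, as in Poonen's treatment of points of high degree \cite{Poo04}.

\begin{lemma}\label{l:equations}
Let $t_1,t_2,\dots$ be independent uniform elements of $\FF_p$, and let $n_1<\dots<n_r$. For $1\leq j\leq r$, let $f_j=\pm t_{n_j}+g_j$, where $g_j\in\FF_p[X_1,\dots,X_h]$ has degree at most $2$ and is determined by $t_1,\dots,t_{n_j-1}$. Then the $f_j$ have a common zero in $k^h$ with probability at most $(4p)^h\bigl(\frac3{2p}\bigr)^r$.
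\end{lemma}
\begin{proof}
Give a closed subset of $k^h$ the weight $\sum_C\deg(C)(4p)^{\dim C}$, summed over its irreducible components. Weight is subadditive, the whole space has weight $(4p)^h$, and a non-empty set has weight at least $1$.

Condition on $t_1,\dots,t_{n_j-1}$, and let $C$ be a component of $\{f_1=\dots=f_{j-1}=0\}$. The polynomial $f_j$ vanishes on $C$ for at most one value of $t_{n_j}$. For the other values, B\'ezout's theorem shows that the weight of $C\cap\{f_j=0\}$ is at most $2/(4p)$ times that of $C$. Each equation thus multiplies the expected weight by at most $\frac1p+\frac1{2p}$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{l:iota_mu}
For $a\leq d$ and $a<s$ respectively, we have
\begin{align*}
\Pr[\iota(\beta)\geq a]&\leq\binom da(4p)^{a(d-a)}\Bigl(\frac3{2p}\Bigr)^{s\binom a2},\\
\Pr[\mu(\beta)\leq a]&\leq d\binom sa(4p)^{d-1+a(s-a)}\Bigl(\frac3{2p}\Bigr)^{(s-a)(d-1)}.
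\end{align*}
\end{lemma}
\begin{proof}
Order the coefficients $b_{\chi_l}(e_i,e_j)$, $i<j$, by increasing $l+i+j$, breaking ties arbitrarily. Say that a vector has {\em pivot} $i$ if its last non-zero coordinate is the $i$-th and equals $1$. If $\chi,v,v'$ have pivots $l,i,j$ with $i\neq j$, then $b_\chi(v,v')$ is $b_{\chi_l}(e_i,e_j)$ plus terms involving only earlier coefficients.

An $a$-dimensional subspace of $V\otimes k$ has a reduced echelon basis. There are $\binom da$ possible sets of pivots, each leaving at most $a(d-a)$ free entries. Isotropy imposes $s\binom a2$ equations of degree at most $2$ on these entries, with distinct last coefficients. Lemma \ref{l:equations} gives the first bound.

If $\mu(\beta)\leq a$, there are a vector $v$ with some pivot $i$, and a subspace of $Z^*\otimes k$ of dimension $s-a$, such that $b_\chi(v,\cdot)=0$ for all $\chi$ in the subspace. There are $d\binom sa$ choices of pivots, each leaving at most $d-1+a(s-a)$ free entries. Apply Lemma \ref{l:equations} to the equations $b_\chi(v,e_j)=0$, where $\chi$ runs over the echelon basis and $j\neq i$.
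\end{proof}

\begin{proposition}\label{p:typical_odd}
For every odd $p$, condition \eqref{e:criterion} is typical.
\end{proposition}
\begin{proof}
Take $a=\lfloor s/100\rfloor$. Since $4p\leq p^3$ and $\frac3{2p}\leq p^{-1/2}$, Lemma \ref{l:iota_mu} gives
\begin{align*}
\Pr[\iota(\beta)\geq a]&\leq2^d\,p^{3ad-s\binom a2/2},\\
\Pr[\mu(\beta)\leq3a]&\leq d\,2^s\,p^{3d+9as-(s-3a)(d-1)/2}.
\end{align*}
For $d/3\leq s\leq2d/3$, the first bound is $p^{-\Omega(d^3)}$. In the second, $9as\leq0.06\,sd$ and $s-3a\geq0.97\,s$, so it is $p^{-\Omega(d^2)}$. Hence typically $\mu(\beta)>3\iota(\beta)$, which implies \eqref{e:criterion} for all $p\geq3$.
\end{proof}

\subsection{Large primes}

\begin{theorem}\label{t:large_p}
Fix $d\geq8$ and $s$ with $\sqrt{2d+2}<s\leq\binom d2$. As $p\to\infty$, the proportion of subspaces $L\leq\bigwedge^2\FF_p^d$ of codimension $s$ for which $W/G_L$ is retract rational is $O(1/p)$.
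\end{theorem}
\begin{proof}
Put $s_0=\lfloor\sqrt{2d+2}\rfloor+1\leq s$ and $a=s_0-2$. Then $s_0^2>2d+2$, and $2s_0<d+3$ because $d\geq8$. These inequalities are equivalent to
\[
s_0\binom{a+1}2>(a+1)(d-a-1),\qquad(s_0-a)(d-1)>d-1+a(s_0-a).
\]
Apply Lemma \ref{l:iota_mu} to the first $s_0$ components of $\beta$. Further components can only decrease $\iota$ and increase $\mu$. So $\iota(\beta)\leq a<\mu(\beta)$ with probability $1-O(1/p)$, and then \eqref{e:criterion} holds once $p>2a+2$.

The linear map $\beta\colon\bigwedge^2V\to Z$ is surjective with probability at least $1/2$. Conditionally on this, its kernel $L$ is uniformly distributed, and $\beta$ is the commutator map of $G_L$. Theorem \ref{t:odd} completes the proof.
\end{proof}

\subsection{Almost all groups}

\begin{theorem}\label{t:main}
For every prime $p$ there is $c>0$ such that, for all large $n$, the variety $W/G$ is retract rational for at most a proportion $p^{-cn^2}$ of the groups $G$ of order $p^n$.
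\end{theorem}
\begin{proof}
For $p=2$, apply Lemma \ref{l:transfer} to Proposition \ref{p:typical_two} and use Theorem \ref{t:two}. For odd $p$, apply it to Proposition \ref{p:typical_odd} and use Theorem \ref{t:odd}.
\end{proof}

\begin{proof}[Proof of the Corollary]
By Theorem \ref{t:SX}(4) and the case $p=2$ of Theorem \ref{t:main}, the complex quotient variety is not retract rational for almost all groups of order at most $x$. Suppose the quotient of the regular representation of such a group were retract rational over some field of characteristic zero. The retraction would be defined over a finitely generated subfield, which embeds in $\CC$. This is impossible.
\end{proof}

\subsection{Bogomolov multipliers in the end}

Let $G$ be of type $(d,s)$. Let $\mathcal K=\{b_\chi\mid\chi\in Z^*\}$, and let $\mathcal K_{\max}$ be the space of alternating forms on $V$ that vanish on every pair $(v,v')$ with $\beta(v,v')=0$. Bogomolov's formula \cite[Lemma 5.1]{Bog87} states that
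\begin{equation}\label{e:bogomolov}
\B_0(G)\cong\mathcal K_{\max}/\mathcal K.
\end{equation}

\begin{theorem}\label{t:B0}
For every prime $p$ there is $c>0$ such that, for all large $n$, at most a proportion $p^{-cn^2}$ of the groups of order $p^n$ have $\B_0(G)\neq0$.
\end{theorem}
\begin{proof}
By Lemma \ref{l:transfer}, it suffices to show that $\mathcal K_{\max}=\mathcal K$ is typical. Assume the conclusion of Lemma \ref{l:radicals}, and let $q\in\mathcal K_{\max}\setminus\mathcal K$. For each $v$, the functional $q(v,\cdot)$ vanishes on $C(v)$, so it equals $b_\chi(v,\cdot)$ for some $\chi$. Thus the radicals $N_\chi$ of the non-zero forms $q-b_\chi$ cover $V$.

For $\chi\neq\chi'$ we have $N_\chi\cap N_{\chi'}\leq\operatorname{rad}b_{\chi-\chi'}$. Hence at most one $N_\chi$ has dimension greater than $(d+\delta)/2$. It has codimension at least $2$, so it covers at most a quarter of $V$. The $N_\chi$ of dimension at most $d-s-2$ together cover at most another quarter. So at least $\frac12p^{(d-\delta)/2}$ elements $\chi$ satisfy $\dim N_\chi\geq d-s-1$. For large $d$, ten of them are linearly independent.

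For fixed $q$ and ten fixed linearly independent $\chi$, the forms $q-b_\chi$ are independent and uniform. By \eqref{e:radical}, the probability that such a configuration exists is at most
\[
p^{\binom d2+10s}\Bigl(4p^{-\binom{d-s-1}2}\Bigr)^{10}\leq p^{-d^2/18+O(d)},
\]
where we used $d-s\geq d/3$.
\end{proof}

\begin{remark}
The groups counted in \eqref{e:JS} with $M\geq2$ therefore have logarithmic density one and natural density zero. By Theorems \ref{t:main} and \ref{t:B0}, almost every group of order $p^n$ has a quotient variety with trivial unramified Brauer group that is not retract rational.
\end{remark}

\end{document}
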